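\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pr}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fm}{\mathfrak M}
\newcommand{\mcc}{\mathcal C}
\newcommand{\mce}{\mathcal E}
\newcommand{\mcs}{\mathcal S}
\newcommand{\mcw}{\mathcal W}
\newcommand{\ol}{\overline}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
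\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Rationality of Exceptional Groups]{Rational Parametrisations of Exceptional Groups and an Arithmetic Application}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rational variety, exceptional group, Albert algebra, Tits construction, Pfister form, number field}

\begin{abstract}
Chernousov and Platonov showed that many isotropic simple groups are rational varieties. For anisotropic groups there is no Bruhat decomposition, and much less is known. We prove that every simple group of type $E_7$ over a number field is rational, and that the same holds in outer type $E_6$ when the Tits algebras are trivial. Both statements follow from rationality theorems, valid over any field of characteristic zero, for groups built from a reduced Albert algebra. The proofs reduce the variety of the group to a tower of two isotropic quadrics.
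\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper has three goals:
\begin{itemize}
\item to describe the isomorphisms between two reduced Albert algebras by a pair of quadratic equations
\item to deduce that a large class of groups of types $E_6$ and $E_7$ are rational varieties
\item to show that this class contains every group of type $E_7$ over a number field.
\end{itemize}

A connected linear algebraic group $G$ over a field $k$ of characteristic zero is unirational. The rationality problem asks which of the following properties it has; each implies the next.
\begin{enumerate}
\item $G$ is \emph{rational}, i.e.\ $k(G)$ is purely transcendental over $k$.
\item $G$ is \emph{stably rational}, i.e.\ $G\times\A^\ell$ is rational for some $\ell$.
\item Over every extension $F/k$, $R$-equivalence on $G(F)$ is trivial and $G$ satisfies weak approximation.
\end{enumerate}
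Platonov \cite{Pl} found spinor groups that are not rational, and Merkurjev \cite{Me96} found adjoint examples. Counterexamples exist even over number fields, since $\SL_1(D)$ is not stably rational when the index of $D$ is divisible by four \cite{Me93}. Thus the arithmetic theorems on $R$-equivalence over the number field itself \cite{Gi,CT} do not decide the question.

Most positive results concern isotropic groups, where the Bruhat decomposition reduces the problem to a Levi subgroup; see Chernousov--Platonov \cite{CP}, Thang \cite{Th} and, for a rank one form of $E_6$, Garibaldi \cite{Ga07}. Among anisotropic groups, Chernousov proved that spinor groups over $\Q$ are rational \cite{Ch81}, and that compact real groups with no factor of type $E_6$, $E_7$ or $E_8$ are stably rational \cite{Ch94}. Recent work on groups of type $E$, such as \cite{Tk,Ce}, is directed mainly at the Kneser--Tits problem. These results leave open the rationality of anisotropic groups of type $E_7$ over a number field. The case that needs the most work is that of a group which is compact at one real place and of hermitian type at another.

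In Section \ref{sec:tors} we give a cancellation lemma, which will let us pass from stable rationality to rationality. In Section \ref{sec:albert} we show that the variety of isomorphisms from a generic isotope of a reduced Albert algebra $J$ to $J$ is, up to a factor $G_2$, given by two equations
\[
\varphi(w_1)=r_1,\qquad \varphi'(w_2)=r_2.
\]
Here $\varphi$ is a quadratic form of dimension $24$ and $\varphi'$ is a subform of dimension $16$ that depends on $w_1$. In our applications $r_2$ is the generic value of a form having a $9$-dimensional subform in common with $\varphi$. The second equation then has a solution simply because $16+9>24$.

In Sections \ref{sec:e6} and \ref{sec:e7} we treat the groups of types $E_6$ and $E_7$ that Tits's construction \cite{Ti} attaches to $J$ and a quadratic field or a quaternion algebra. The main hypothesis is that the norm form of the latter lies in a certain $4$-fold Pfister form associated to $J$. Each group is a torsor over a rational homogeneous space. The hypothesis allows us to move a generic point of that space onto a cubic hypersurface, where the torsor can be computed. For $E_7$ the computation also uses the linear subspaces of the Freudenthal variety. The use of Pfister forms to turn a group variety into a quadric goes back to the work on spinor groups cited above.

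In Section \ref{sec:arith} we check the hypotheses over number fields and obtain our main result, Theorem \ref{thm:main}: \emph{over a number field, all simple groups of type $E_7$, and all simple groups of outer type $E_6$ with trivial Tits algebras, are rational.} We do not treat type $E_8$, trialitarian $D_4$, or outer $E_6$ with nontrivial Tits algebras. The standard facts on Albert algebras that we use are listed in Appendix \ref{sec:app} as (A1)--(A5).

\section{Torsors and cancellation}\label{sec:tors}

Throughout, $k$ is a field of characteristic zero and varieties are geometrically integral. We write $X\sim Y$ if $X$ and $Y$ are birational over $k$. A variety over the function field of a $k$-variety is regarded, up to birational equivalence, as a $k$-variety. By a \textbf{generic vector} of a quadratic space we mean the generic point either of the space or of an affine hyperplane missing the origin.

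Quadratic forms are nondegenerate. We use freely that an isotropic quadric of positive dimension is rational, as is the cone over it, and that the nonzero values of a Pfister form are similarity factors \cite{La}. We fix an octonion algebra $O$ over $k$ with norm $n$, and put $A=\Aut(O)$.

\begin{lem}\label{lem:rost}
Let $H$ be $A$, or $\SL_1(Q)$ for a quaternion algebra $Q$. Then $H$ is rational. If $H$ is a subgroup of odd Dynkin index in a simply connected absolutely simple group $G$, then $G\to G/H$ has a rational section.
\end{lem}
\begin{proof}
The group $\SL_1(Q)$ is a quadric with a point. The group $A$ acts simply transitively on the Cayley--Dickson generating triples with prescribed norms. These form a tower of three quadrics, each of which has a point by Witt cancellation.

For both groups the Rost invariant $H^1(F,H)\to H^3(F,\Q/\Z(2))$ is killed by $2$ and has trivial kernel. The Rost invariant of $G$ restricts to that of $H$ multiplied by the Dynkin index; see \cite{GMS} and \cite[\S\S31, 33]{KMRT}. Hence $H^1(F,H)\to H^1(F,G)$ has trivial kernel for all $F/k$. The generic fibre of $G\to G/H$ lies in this kernel.
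\end{proof}

\begin{lem}[Cancellation]\label{lem:cancel}
Let $A$ act generically freely on $X$ and $Y$, and suppose that $X\to X/A$ has a rational section. If $X\times\A^\ell$ and $Y\times\A^\ell$ are $A$-equivariantly birational, where $\ell\le14$ and $A$ acts trivially on $\A^\ell$, then $X\sim Y$.
\end{lem}
\begin{proof}
The generic fibre of $Y\to Y/A$ acquires a point over a purely transcendental extension, so it has a point. Since $A$ is rational of dimension $14$,
\[
X\sim X/A\times\A^{14}\sim Y/A\times\A^{14}\sim Y.\qedhere
\]
\end{proof}

\section{Isomorphisms of reduced Albert algebras}\label{sec:albert}

For $a=(a_1,a_2,a_3)$ with $a_1a_2a_3=1$, let $J=J(a)$ be the reduced Albert algebra of Appendix \ref{sec:app}, with diagonal idempotents $e_1,e_2,e_3$. Put
\[
\varphi=n\otimes\qf{a_1,a_2,a_3},\qquad \pi=n\otimes\qf{1,a_1}.
\]
We call $\varphi$ the \textbf{form of $J$}; it determines $J$ by (A4). The Pfister form $\pi$ depends on the choice of $e_1$. The isotope of $J$ with unit $p$ is denoted by $J^p$.

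\begin{lem}\label{lem:trivial}
If $\nu$ is a nonzero value of $\pi$ over $F$ and $p=\nu e_1+e_2+e_3$, then $J^p\cong J$ over $F$.
\end{lem}
\begin{proof}
By (A5) the form of $J^p$ is $a_1n\perp\nu a_2\pi\cong a_1n\perp a_2\pi\cong\varphi$.
\end{proof}

\begin{prop}\label{prop:isom}
Let $r_1,r_2$ be indeterminates and $J'=J(r_1,r_2,1/r_1r_2)$. Over $k(r_1,r_2)$, the variety $\Isom(J,J')$ is birational to the product of $A$ with the variety
\begin{equation}\label{eq:two}
\varphi(w_1)=r_1,\qquad\varphi'(w_2)=r_2,
\end{equation}
where $\varphi'$ is a $16$-dimensional subform of $\varphi$ over $k(w_1)$.
\end{prop}
\begin{proof}
Let $Z$ be the $k$-variety whose points are a frame $(e_1',e_2',e_3')$ of $J$ together with elements $u_1,u_2$ of its Peirce spaces $J_{23},J_{31}$. Map $Z$ to $\A^2$ by $r_i=\frac12T(u_i,u_i)$. By (A3), $\Isom(J',J)$ is a generically trivial $A$-torsor over the generic fibre of this map. We introduce coordinates on $Z$.

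By (A2) the generic primitive idempotent is
\[
e_1'=\tau^{-1}g_{y,z}e_1,\qquad\tau=1+a_3n(y)+a_2n(z),
\]
with $y,z\in O$. The contragredient of $g_{y,z}$ identifies $q_{e_1'}$ with $\tau q_{e_1}$. Choose over $k(y,z)$ an isomorphism $J\cong J(b)$ under which $e_1'$ is the first diagonal idempotent. By (A1) and Witt cancellation, $b_1n\cong a_1\tau n$, and this is the form $\frac12T(u,u)$ on $J_{23}$ for any frame beginning with $e_1'$.

In the same way, the generic primitive idempotent $e_2'$ orthogonal to $e_1'$ depends on one octonion $y'$, and the form on $J_{31}$ is $b_2(1+b_1n(y'))n$. Fixing isometries, we obtain birational coordinates $(y,z,y',c,c')\in O^5$ on $Z$ in which
\[
r_1=a_1\bigl(1+a_3n(y)+a_2n(z)\bigr)n(c),\qquad r_2=b_2\bigl(1+b_1n(y')\bigr)n(c').
\]
Now make the birational substitution $w_1=(c,yc,zc)$, $w_2=(c',y'c')$. Then $r_1$ is the value at $w_1$ of $n\otimes\qf{a_1,a_1a_3,a_1a_2}\cong\varphi$. Likewise $r_2$ is the value at $w_2$ of $\varphi'=n\otimes\qf{b_2,b_1b_2}$, a subform of $n\otimes\qf{b_1,b_2,b_3}\cong\varphi$.
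\end{proof}

\begin{cor}\label{cor:tower}
Let $B$ be a quadratic form of dimension at least $2$ over $k$ that represents $1$, and let $t$ be a generic vector of $B$. Let $\psi$ be a form over $k(t)$ that has a $9$-dimensional subform in common with $\varphi$, and let $v$ be a generic vector of $\psi$. Put
\[
r_1=a_1B(t),\qquad r_2=\psi(v),\qquad J'=J(r_1,r_2,1/r_1r_2).
\]
Then the $k(t,v)$-variety $\Isom(J,J')$ is rational over $k$.
\end{cor}
\begin{proof}
Since $r_1,r_2$ are algebraically independent, Proposition \ref{prop:isom} applies. We must show that $k(t,v,w_1,w_2)$, subject to \eqref{eq:two}, is rational over $k$. The subfield $k(t,w_1)$ is rational because $\varphi\perp-a_1B$ is isotropic. Over this subfield, $\varphi'$ and a $9$-dimensional subform of $\psi$ both embed in the $24$-dimensional form $\varphi$, so their images share a nonzero vector. Therefore $\varphi'\perp-\psi$ is isotropic, and adjoining $(v,w_2)$ gives a rational extension.
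\end{proof}

\section{$E_6$}\label{sec:e6}

\subsection{The unitary group of an Albert algebra}
Let $K=k(\sqrt d)$ be a quadratic field extension, with conjugation $z\mapsto\bar z$. From now on $K$-varieties are regarded as $k$-varieties by Weil restriction, which doubles dimensions and preserves rationality. For all the fields $F$ that occur, $F\otimes K$ is a field.

Let $\Un(J)$ be the group of norm similarities of $J_K$ that preserve the hermitian form $T(x,\bar y)$. The subgroup $G$ that preserves the norm is simply connected of outer type $E_6$. The quotient $\ol G$ of $\Un(J)$ by the scalars $\Un(1)$ is the corresponding adjoint group. These groups are studied in \cite{GP}.

The orbit of $1$ is the variety of \textbf{unitary elements}
\[
\mcs(J)=\{u\in J_K\mid\bar u=u^{-1}\}=\Un(J)/\Aut(J).
\]
It is rational of dimension $27$, by the Cayley transform. For $u\in\mcs(J)(F)$, the fixed space $J_u$ of $x\mapsto U_u\bar x$ is an Albert algebra over $F$ with unit $u$ and norm $N/N(u)$. The fibre of $\Un(J)\to\mcs(J)$ over $u$ is $\Isom(J,J_u)$.

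\begin{lem}\label{lem:ju}
Let $D\subset J_F$ be a commutative associative subalgebra and let $z\in D\otimes K$ be invertible. If $u=z\bar z^{-1}$ and $p=z\bar z$, then $J_u\cong J^p$.
\end{lem}
\begin{proof}
The norm similarity $U_z$ maps $J_F$ onto $J_u$ and $p^{-1}$ to $u$, while $U_p$ maps $p^{-1}$ to $p$.
\end{proof}

\subsection{Rationality}
\begin{thm}\label{thm:e6}
If $\qf{1,-d}$ is a subform of $\pi$, then $G$ and $\ol G$ are rational.
\end{thm}
\begin{proof}
The identity $N(u^{-1}-u'^{-1})=-N(u-u')/N(u)N(u')$ shows that the relation $N(u-u')=0$ on $\mcs(J)$ is defined over $k$. It is invariant under $\Un(J)$. Let $\Sigma$ be the hypersurface $N(u-1)=0$ and let $E$ be its preimage in $\Un(J)$.

We first reduce to $E$. For $\zeta\in\Un(1)$ put $u_\zeta=\zeta e_1+e_2+e_3$. The equation $N(u-u_\zeta)=0$ has degree one in $\zeta$, so it defines a dominant rational map $\mcs(J)\dashrightarrow\Un(1)$. Write the generic $\zeta$ as $z/\bar z$. Since $z\bar z$ is a value of $\pi$, Lemmas \ref{lem:ju} and \ref{lem:trivial} give $g\in\Un(J)(k(\zeta))$ with $g1=u_\zeta$. The generic fibre of our map is therefore birational to $g\Sigma$, and left translation by $g$ yields
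\begin{equation}\label{eq:e6}
\Un(J)\sim\Un(1)\times E,
\end{equation}
equivariantly for the right action of $\Aut(J)$.

Next we compute $E$. A generic $u\in\Sigma$ has the simple eigenvalue $1$. The corresponding primitive idempotent $e$ is the same for $u$ and for $u^{-1}=\bar u$, so it lies in $J$. The Cayley transform in $J_0(e)$ then parametrises $\Sigma$ birationally by the pairs $(e,x)$ with $x\in J_0(e)$:
\[
u=z\bar z^{-1},\qquad z=e+x+\sqrt d\,(1-e).
\]
Over the rational field $k(e)$, identify $J$ with some $J(b)$ so that $e=e_1$. Write $x=\xi_2e_2+\xi_3e_3+c[1]$ and put
\[
\lambda=\xi_2^2-d+b_1n(c),\qquad t=(\xi_2+\sqrt d)(\xi_3+\sqrt d)-b_1n(c),\qquad s=t\bar t.
\]
Then $z\bar z=e_1+p_0$, where $p_0\in J_0(e)$ has $e_2$-coordinate $\lambda$ and $q_e(p_0)=s$. By (A2) it is $\Str(J)$-equivalent to $e_1+\lambda e_2+(s/\lambda)e_3$. By Lemma \ref{lem:ju} and (A5), the form of $J_u$ is
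\begin{equation}\label{eq:form6}
n\otimes\qf{b_1s,\ b_2s\lambda,\ b_3\lambda}.
\end{equation}

For fixed $(\xi_2,c)$, the map from $\xi_3$ to the class of $t$ in the projective line of the $k$-space $K$ is fractional linear with determinant $\pm\lambda\neq0$. As only the square class of $s$ matters, we may take $t$ to be a generic vector of $\qf{1,-d}$, independent of $(\xi_2,c)$. Moreover $b_3\lambda$ is the value at a generic vector of
\[
\psi=\qf{b_3,-db_3}\perp b_2n,
\]
which shares $\qf{b_3}\perp b_2n$ with $\varphi$. Corollary \ref{cor:tower}, applied over $k(e)$, shows that $E$ is rational.

It remains to cancel $\Un(1)$. The element $\zeta U_{u_\zeta}^{-1}\in\Un(J)$ multiplies the norm by $\zeta$, so $\Un(J)\cong\Un(1)\times G$ as right $G$-varieties. The subgroup $A\subset\Aut(J)\subset G$ has Dynkin index one. Hence $G\sim E$ by \eqref{eq:e6} and Lemmas \ref{lem:rost} and \ref{lem:cancel}. Finally, the $\Un(1)$-torsor $\Un(J)/A\to\ol G/A$ is induced from the centre of $G$, which has order $3$. It is generically trivial, because $H^1(F,\Un(1))$ is killed by $2$. Thus $\Un(1)\times G\sim\Un(1)\times\ol G$ equivariantly for $A$, and $G\sim\ol G$ by Lemma \ref{lem:cancel}.
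\end{proof}

The proof has the following consequence, which is needed for $E_7$; compare \cite{GP}.

\begin{cor}\label{cor:induced}
Suppose that $K$ embeds in $O$, and let $J'=J(a')$ be defined over $F$. The $\Un(J)$-torsor induced from $\Isom(J,J')$ is birational over $F$ to $\A^{27}\times\Isom(J,J')$.
\end{cor}
\begin{proof}
Now $\qf{1,-d}\subset n$, so the proof above applies to every $J(a')$. In \eqref{eq:form6}, $s$ is a value of $n$ and $\lambda$ is a value of $n\otimes\qf{1,b_1}$. That form is therefore isometric to $n\otimes\qf{b_1,b_2,b_3}$. Together with \eqref{eq:e6}, this shows that $J'_u\cong J'$ for the generic $u\in\mcs(J')$.

The induced torsor consists of the norm similarities $g:J\otimes K\to J'\otimes K$ that preserve the hermitian forms. It maps to the rational variety $\mcs(J')$ by $g\mapsto g1$, with generic fibre $\Isom(J,J'_u)\cong\Isom(J,J')$.
\end{proof}

\section{$E_7$}\label{sec:e7}

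In this section $K=k(\sqrt d)$ embeds in $O$, and $Q=(d,q)$ is a quaternion algebra containing $K$. We write its elements as pairs $t=(t_0,t_1)\in K^2$, with $\Nrd t=t_0\bar t_0-qt_1\bar t_1$.

\subsection{The $56$-dimensional representation}
Let $\fm=k\oplus J\oplus J\oplus k$, put $m(x)=(1,x,x^\#,N(x))$, and let $\mcc$ be the closure of the set of multiples of the $m(x)$. We identify $J$ with an open subset of $\pr(\mcc)$. The space $\fm$ carries a symplectic form with
\[
\omega(m(x),m(x'))=N(x'-x).
\]
The translations of $J$ and their conjugates by the inversion lift to unipotent maps of $\fm$. They generate a simply connected group $G_0$ of type $E_7$ that preserves $\mcc$ and $\omega$. For a subspace $J_1\subset J$, let $G_0(J_1)$ be the subgroup obtained by using only translations by $J_1$. We need the following standard geometric facts; see \cite{Lo,Ga01}.
\begin{itemize}
\item[(B1)] The pairs of points of $\pr(\mcc)$ on which $\omega\ne0$ form one orbit. The stabiliser of $(0,\infty)$ in the adjoint group is $\Str(J)$.
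\item[(B2)] The pairs $(P,P')$ of $2$-dimensional subspaces of $\mcc$ that are perfectly paired by $\omega$ form one orbit. The stabiliser is a Levi subgroup of type $D_5A_1$, whose factor $A_1$ acts as $\SL(P)$.
\item[(B3)] $G_0(k1)\cong\SL_2$ has Dynkin index $3$, contains the centre, and commutes with $\Aut(J)$. The $G_0(ke_i)$ are three commuting copies of $\SL_2$, whose central elements act on $J$ by $U_{1-2e_i}$.
\item[(B4)] For $e=e_1$, the group $G_0(J_0(e))$ is the spinor group of
\[
\fm_e=\{(\alpha,x,\eta e,0)\mid x\in J_0(e)\},\qquad f=q_e(x)-\alpha\eta,
\]
and $\mcc\cap\fm_e=\{f=0\}$. The kernel of its action on $\fm_e$ is generated by the product of the central elements of $G_0(ke_2)$ and $G_0(ke_3)$.
\end{itemize}

Let $G$ be the twist of $G_0$ by $Q\in H^1(k,\PGL_2)$, that is, by the antilinear map $x\mapsto(q\bar x)^{-1}$. This is the group that Tits's construction attaches to $Q$ and $J$, and its Tits algebra is $Q$. Equivalently, $G$ consists of the elements of $G_0$ over $K$ that preserve the hermitian form
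\[
h(\alpha,x,x',\beta)=\alpha\bar\alpha-qT(x,\bar x)+q^2T(x',\bar x')-q^3\beta\bar\beta
\]
on $\fm_K$. The copies of $\SL_2$ in (B3) become copies of $\SL_1(Q)$. The group in (B4) becomes $\Spin(V)$, where $V$ is the fixed space of
\[
\sigma(\alpha,x,\eta e,0)=(q\bar\eta,\ \bar x^\iota,\ q^{-1}\bar\alpha e,\ 0).
\]
Indeed the polar form of $f$ satisfies $f(m,\sigma m)=-h(m)/q$. A vector of $V$ is given by $\alpha\in K$ and $x=\xi e_2+\bar\xi e_3+\sqrt d\,c[1]$ with $\xi\in K$, $c\in O$, and on it
\begin{equation}\label{eq:f}
f=\xi\bar\xi-q^{-1}\alpha\bar\alpha-da_1n(c).
\end{equation}
Since $-d$ is a value of $n$, we have $f|_V\cong\Nrd\perp a_1n$.

Let $\ol G$ be the adjoint group of $G$. By (B1), the open subset $h\neq0$ of $\pr(\mcc_K)$ is $\ol G/\Un(J)$, with base point $0$. For a point $x$ of it, or a vector spanning $x$, let $E_x=\{g\in\ol G\mid g0=x\}$. This $\Un(J)$-torsor depends only on the $\ol G(F)$-orbit of $x$.

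\begin{lem}\label{lem:diag}
Let $x=\sum z_ie_i$, with $z_i\in F\otimes K$ and $p_i=1-qz_i\bar z_i\ne0$.
\begin{enumerate}
\item $E_x$ is induced from $\Isom(J,J^p)$, where $p=\sum p_ie_i$.
\item If $z_1=0$ and $\rho\in\SO(V)(F)$ has spinor norm $\lambda$, then $E_{\rho x}$ is induced from $\Isom(J,J^{p'})$, where $p'=e_1+\lambda p_2e_2+\lambda p_3e_3$.
\end{enumerate}
\end{lem}
\begin{proof}
In the $i$-th copy of $\SL_1(Q)$ take the element
$p_i^{-1/2}\left(\begin{smallmatrix}1&z_i\\ q\bar z_i&1\end{smallmatrix}\right)$, defined over $F(\sqrt{p_i})$. The product $g$ of these three elements maps $0$ to $x$. Its cocycle has values in the group generated by the $U_{1-2e_i}$ and corresponds to the square classes $(p_1,p_2,p_3)$. Now apply (A5).

For part two, lift $\rho$ to $\tilde\rho\in\Spin(V)$ over $F(\sqrt\lambda)$. Here $g$ also lies in $\Spin(V)$, so by (B4) the cocycle of $\tilde\rho g$ corresponds to $(1,\lambda p_2,\lambda p_3)$.
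\end{proof}

\begin{lem}\label{lem:line}
Let $m,y\in\mcc(F\otimes K)$ span a plane $P\subset\mcc$ on which $h$ is nondegenerate. If $h(m)=h(y)\ne0$, then $E_m\cong E_y$.
\end{lem}
\begin{proof}
Nondegeneracy says that $\omega$ pairs $P$ perfectly with its image under the twisting map. By (B2) the stabiliser of this pair, which is defined over $F$, contains a subgroup acting on $P$ as $\SU(h|_P)$. By Witt's theorem an $F$-point of this subgroup maps $m$ to $y$.
\end{proof}

\subsection{Singular elements and idempotents}
Let $\Sigma\subset J_K$ be the hypersurface $N(x)=0$, of dimension $52$ over $k$. For a primitive idempotent $e$ of $J$ define
\[
X_e=\{x_0+s\mid x_0\in J_0(e)_K,\ s\in J_{1/2}(e)_K,\ s^\#=0\}.
\]
As $J_K$ is split, (A1) shows that $X_e$ is a variety of dimension $42$ over $k$. Its points satisfy $N(x)=0$ and $x^\#\times e=0$.

\begin{prop}\label{prop:incidence}
Let $I=\{(e,x)\mid x\in X_e\}$. The projection $I\to\Sigma$ is dominant, and its generic fibre is rational of dimension $6$.
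\end{prop}
\begin{proof}
Let $x\in\Sigma(F)$ and $\eps=x^\#$, and assume that $\eps\times\bar\eps\ne0$. This holds at the generic point of $I$. Indeed, geometrically $x$ and $\bar x$ are independent, and we may take $\eps=e-s$ and $\bar\eps=e-s'$ for pure spinors with $s\times s'\ne0$. We claim that the lines spanned by rank one elements $w\in J$ with $\eps\times w=\bar\eps\times w=0$ form a smooth isotropic quadric of dimension $6$.

The element $\eps\times\bar\eps=(\eps+\bar\eps)^\#$ of $J_F$ has rank one. By (A2) we may apply an element of $\Str(J)(F)$ and assume that it is a multiple of $e_1$. Then $\alpha\eps+\beta\bar\eps$ lies in $J_0(e_1)$ whenever $\alpha\beta\neq0$, by (A1). So $\eps$ and $\bar\eps$ are isotropic vectors of $q_{e_1}$, and they span a plane $P$ defined over $F$ and isometric to some $\mu\qf{1,-d}$. Since $P$ contains anisotropic vectors, \eqref{eq:peirce} shows that $P\times w=0$ if and only if $w$ lies in the orthogonal complement $P^\perp\subset J_0(e_1)$. The rank one elements of $P^\perp$ are its isotropic vectors.

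The $8$-dimensional form $P^\perp$ is Witt equivalent to $-a_1n\perp-\mu\qf{1,-d}$, which has dimension $10$ and is therefore isotropic. The latter is the trace form of a hermitian form over $F\otimes K$, so its Witt index is even. The index is thus at least $2$, and $P^\perp$ is isotropic. This proves the claim.

Finally, $\dim I=16+42=\dim\Sigma+6$, and the general fibres lie in these quadrics. So the projection is dominant and its generic fibre is dense in the quadric.
\end{proof}

We also need a family of linear subspaces that sweeps out $X_e$. For a pure spinor $s$, let $A_s\subset J_0(e)_K$ be its $5$-dimensional annihilator. By \eqref{eq:peirce} the map $\#$ vanishes on $A_s+Ks$, so $x\mapsto m(x)$ is affine linear on each coset of this space. We obtain linear subspaces
\[
W=\operatorname{span}m(x_0+A_s)\ \subset\ M_W=\operatorname{span}m(x_0+A_s+Ks)\ \subset\ \mcc_K
\]
of dimensions $6$ and $7$ over $K$. The space $W$ is maximal isotropic in $V\otimes K$, and it determines $Ks$ and $x_0+A_s$. The spaces $W$ depend on $10+5$ parameters over $K$, so they fill a dense open subset of one of the two families of maximal isotropic subspaces. Call that family $\mcw$. By construction, the cone over $X_e$ is birational to $\{(W,y)\mid W\in\mcw,\ y\in M_W\}$.

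For generic $W\in\mcw$ we have $W\cap\sigma W=0$. Indeed $f|_V$ is the trace form of a hermitian form over $K$, an eigenspace of the action of $K$ has this property, and a reflection of $V$ exchanges the two families. For such $W$,
\begin{equation}\label{eq:real}
W\to V,\quad m\mapsto m+\sigma m,\quad\text{is bijective, and}\quad h(m)=-qf(m+\sigma m).
\end{equation}

\subsection{Rationality}
\begin{thm}\label{thm:e7}
Suppose that $Q$ and $O$ have a common quadratic subfield $K$, and that the norm form of $Q$ is a subform of $\pi$. Then $G$ and $\ol G$ are rational.
\end{thm}
\begin{proof}
We work with the variety
\[
\mce=\{(g,y,t)\in\ol G\times\mcc_K\times Q\mid g\in E_y,\ h(y)=\Nrd t\ne0\},
\]
on which $A\subset\Un(J)$ acts from the right. Let $\widehat G=G\cdot\Gm$ be the group generated by $G$ and the scalars of $k$. Its elements $\gamma$ multiply $h$ by a scalar $\mu(\gamma)$, and $\ker\mu=G$. By (B3) it contains $Q^*=\SL_1(Q)\cdot\Gm$, on which $\mu=\Nrd$. The map
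\[
G\times Q^*\times K^*\to\mce,\qquad(g,\tau,\alpha)\mapsto\bigl(g\tau,\ \alpha g\tau\,m(0),\ \tau\alpha\bigr)
\]
identifies $\mce$ with $G\times(Q^*\times K^*)/\Gm$. To invert it, lift the first component to $\gamma\in\widehat G$, define $\alpha$ by $y=\alpha\gamma m(0)$, and put $\tau=t\alpha^{-1}$, $g=\gamma\tau^{-1}$. Thus
\begin{equation}\label{eq:s0}
\mce\sim G\times\A^5.
\end{equation}
This equivalence and \eqref{eq:s1}--\eqref{eq:s3} below are $A$-equivariant.

\emph{Reduction to $\Sigma$.} For generic $x\in J_K$ the equation $N(x-ze_1)=0$ has exactly one solution $z\in K$. This defines a dominant rational map $\mce\dashrightarrow\A^2$, whose generic fibre is given by $\omega(m(ze_1),y)=0$. Since $1-qz\bar z$ is a value of $\pi$, Lemmas \ref{lem:diag} and \ref{lem:trivial} show that $E_{ze_1}$ is trivial over $k(z)$. By Hilbert's Theorem 90 there is $\gamma\in\widehat G(k(z))$ with $\gamma m(0)=\alpha\,m(ze_1)$ for some $\alpha$. Then $\mu(\gamma)=\alpha\bar\alpha(1-qz\bar z)$ is the reduced norm of some $\tau$. The map $(g,y,t)\mapsto(\gamma g,\gamma y,\tau t)$ identifies the part $\mce_\Sigma$ of $\mce$ above $\Sigma$ with the generic fibre. Writing $\mce_I$ for the pullback of $\mce_\Sigma$ to $I$ and using Proposition \ref{prop:incidence}, we get
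\begin{equation}\label{eq:s1}
\mce\sim\A^2\times\mce_\Sigma,\qquad\mce_\Sigma\times\A^6\sim\mce_I.
\end{equation}

\emph{Reduction to $\fm_e$.} Work over the rational field $k'=k(e)$, and identify $J$ with some $J(b)$ so that $e=e_1$. Then $\mce_I$ is the torsor $E_y$ over
\[
Z=\{(W,y,t)\mid W\in\mcw,\ y\in M_W,\ h(y)=\Nrd t\},
\]
which has dimension $47$ over $k'$. Put $s=\Nrd t$ and $m_t=(t_0,t_1e_2,0,0)$, so that $f(m_t)=0$ and $h(m_t)=s$. Write $m_t=v_1+\sqrt d\,v_2$ with $v_1,v_2\in V$. By \eqref{eq:real}, $W$ contains a unique vector of the form $m=v_1+\sqrt d\,v'$, and $h(m)=s$. The condition $f(m)=0$ says that $v'$ lies on the $10$-dimensional affine quadric
\[
S=\{v'\in v_1^\perp\mid f(v')=f(v_2)\}.
\]

The map $W\mapsto v'$ commutes with $\SO(v_1^\perp)$, so it is dominant. Its generic fibre consists of the $W\in\mcw$ containing $m$. This is the Weil restriction of a family of maximal isotropic subspaces of the split form $m^\perp/m$, so it is rational of dimension $20$. For generic $(t,W)$, the vector $y$ runs over the $13$-dimensional quadric $h(y)=s$ in $M_W$, which is rational because it contains $m$. Hence $k'(Z)$ is purely transcendental of degree $33$ over $k'(t,v')$.

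At the generic point of $Z$, the form $h$ is nondegenerate on the plane spanned by $m$ and $y$, since the last quadric has geometric points in $W$ that are orthogonal to $m$. That plane lies in $M_W\subset\mcc$, so $E_y\cong E_m$ by Lemma \ref{lem:line}. Regarding $E_m$ as a variety over $k'(t,v')$, we conclude that
\begin{equation}\label{eq:s3}
\mce_I\sim\A^{33}\times E_m.
\end{equation}

\emph{Computation of $E_m$.} Let $\rho_v$ denote the reflection in $v$. Stereographic projection from $v_2$ parametrises $S$ birationally by $v'=\rho_v(v_2)$, where $v$ is a generic vector in an affine hyperplane of $v_1^\perp$.

The vectors $v_1,v_2$ lie in the $4$-dimensional subspace $c=0$ of \eqref{eq:f}, which is isometric to
\[
\Nrd\cong s\Nrd\cong s\qf{1,-d}\perp-qs\qf{1,-d}.
\]
Since $f(v_1)=-s/4q$, they span a plane isometric to $-qs\qf{1,-d}$. By Witt cancellation there is a vector $v_0$ orthogonal to both, with $f(v_0)=s$. The rotation $\rho=\rho_v\rho_{v_0}$ maps $m_t$ to $m$ and has spinor norm $\lambda=sf(v)$.

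Apply part two of Lemma \ref{lem:diag} to the point $(t_1/t_0)e_2$ spanned by $m_t$. Here $p_2=s/t_0\bar t_0$ and $p_3=1$, and $t_0\bar t_0$ is a value of $n$. By (A5), $E_m$ is induced from $\Isom(J,J')$, where $J'$ has the form
\[
n\otimes\qf{b_1s,\ b_2sf(v),\ b_3f(v)}.
\]
This is the algebra of Corollary \ref{cor:tower} for $B=\Nrd$ and $\psi=b_3f|_{v_1^\perp}$. The hyperplane $v_1^\perp$ contains the octonion summand of \eqref{eq:f} and a nonzero vector of the plane $\alpha=c=0$. Hence $\psi$ contains $b_2n\perp\qf{b_3\xi\bar\xi}$ for some $\xi\ne0$. This is a $9$-dimensional subform of $\varphi$, because $\xi\bar\xi$ is a value of $n$. By Corollaries \ref{cor:tower} and \ref{cor:induced}, $E_m$ is rational over $k'$, and so over $k$.

\emph{Cancellation.} Equations \eqref{eq:s0}--\eqref{eq:s3} combine to an $A$-equivariant equivalence
\[
G\times\A^{11}\sim(E_m\times\A^{24})\times\A^{11}.
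\]
Since $A$ has Dynkin index one in $G$, Lemmas \ref{lem:rost} and \ref{lem:cancel} show that $G$ is rational.

Finally, $G$ and $\ol G$ are torsors over the same variety $G/\SL_1(Q)=\ol G/\PGL_1(Q)$, under rational groups of dimension $3$. The first torsor is generically trivial by (B3) and Lemma \ref{lem:rost}. The generic fibre of the second is trivial in $H^1(F,\ol G)$, hence in $H^2(F,\mu_2)$. It is therefore trivial, because a quaternion algebra is determined by its Brauer class. Thus $\ol G\sim G$.
\end{proof}

\section{An arithmetic application: groups over number fields}\label{sec:arith}

Let $k$ be a number field. We use the Hasse principle for adjoint groups $\ol G$, namely that $H^1(k,\ol G)\to\prod_vH^1(k_v,\ol G)$ is injective. We also use Kneser's theorem that at a finite place a class in $H^1(k_v,\ol G)$ is determined by its Tits class. Both are in \cite[Chapter 6]{PR}. In types $E_6$ and $E_7$, a class in $H^1(\R,\ol G)$ is determined by the corresponding real form.

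\begin{thm}\label{thm:main}
Let $H$ be an absolutely simple algebraic group, simply connected or adjoint, over a number field $k$. If $H$ has type $E_7$, or has outer type $E_6$ and trivial Tits algebras, then $H$ is rational over $k$.
\end{thm}
\begin{proof}
Let $S_0$ be the set of real places at which $H$ is compact. Choose $a_1\in k^*$ positive at $S_0$ and negative at all other real places, and put $a=(a_1,1,a_1^{-1})$. In both cases $O$ will be definite at $S_0$. Then $\pi$ is positive definite at $S_0$ and hyperbolic at every other place. By the Hasse--Minkowski theorem, $\pi$ contains every form of dimension at most $4$ that is positive definite at $S_0$.

Suppose that $H$ has type $E_7$. Its Tits class is that of a quaternion algebra $Q$. Choose $O$ to be definite exactly at the real places where $H$ is compact or hermitian. The real completions of the group $G$ of Section \ref{sec:e7} are as follows.
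\begin{center}
\begin{tabular}{c||c|c}
& $O$ split & $O$ definite\\ \hline\hline
$Q$ split & $E_{7(7)}$ & $E_{7(-25)}$\\ \hline
$Q$ definite & $E_{7(-5)}$ & compact
\end{tabular}
\end{center}
In the first row $G=G_0$. In the second row the Tits algebra is nontrivial, which leaves the two forms shown. Of these, the left one contains a split $F_4$, while on the right the place belongs to $S_0$ and $h$ is definite. Here $K$ is any totally imaginary quadratic extension that splits $Q$; it embeds in both $Q$ and $O$. By the Hasse principle $H$ is isomorphic to $G$ or $\ol G$. As $Q$ is definite at $S_0$, Theorem \ref{thm:e7} applies.

Suppose that $H$ has outer type $E_6$, and let $K$ be the quadratic extension over which it becomes inner. Choose $O$ to be definite exactly at the real places where $H$ is not quasi-split. The group $G$ of Section \ref{sec:e6} has trivial Tits algebras and is quasi-split wherever $O$ splits. At the remaining places it is $E_{6(-26)}$ if $K$ splits. Otherwise it is compact or $E_{6(-14)}$, according as $T$ has signature $(27,0)$ or $(11,16)$, that is, according to the sign of $a_1$. Again $H$ is isomorphic to $G$ or $\ol G$. As $K$ is imaginary at $S_0$, Theorem \ref{thm:e6} applies.
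\end{proof}

\begin{cor}
For $H$ as in Theorem \ref{thm:main} and any field extension $F/k$, all points of $H(F)$ are $R$-equivalent, and $H(F)$ is dense in $\prod_{v\in S}H(F_v)$ for every finite set $S$ of inequivalent absolute values of $F$.
\end{cor}

\appendix
\section{Reduced Albert algebras in coordinates}\label{sec:app}

For $a_1a_2a_3=1$, the algebra $J=J(a)$ consists of the elements $x=\sum\xi_ie_i+\sum c_i[i]$ with $\xi_i\in k$ and $c_i\in O$. Its unit is $e_1+e_2+e_3$, and its norm and trace form are
\[
N(x)=\xi_1\xi_2\xi_3-\sum a_i\xi_in(c_i)+\tr(c_1c_2c_3),\qquad T(x,x)=\sum\xi_i^2+2\sum a_in(c_i).
\]
The adjoint is defined by $N(x+y)=N(x)+T(x^\#,y)+T(x,y^\#)+N(y)$. We put $x\times y=(x+y)^\#-x^\#-y^\#$ and $U_xy=T(x,y)x-x^\#\times y$. The group of norm similarities is $\Str(J)$. If $g$ multiplies $N$ by $\nu$, then $(gx)^\#=\nu\,g^{*-1}x^\#$, where $g^*$ is the adjoint of $g$ for $T$. A nonzero $x$ has \textbf{rank one} if $x^\#=0$. The primitive idempotents are the rank one elements of trace one, and a \textbf{frame} is a triple of orthogonal primitive idempotents. The following facts are standard; see \cite[Chapters 5 and 7]{SV} and \cite[Chapter IX]{KMRT}.

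\begin{itemize}
\item[(A1)] For $e=e_1$ we have $J=ke\oplus J_0(e)\oplus J_{1/2}(e)$, where $J_0(e)=e\times J$ has coordinates $(\xi_2,\xi_3,c_1)$ and $J_{1/2}(e)$ has coordinates $(c_2,c_3)$. On $J_0(e)$ put $q_e=\xi_2\xi_3-a_1n(c_1)$ and $(\xi_2,\xi_3,c_1)^\iota=(\xi_3,\xi_2,-c_1)$. With respect to this decomposition,
\begin{equation}\label{eq:peirce}
(\xi e+x+s)^\#=q_e(x)e+(\xi x^\iota+s^\#)+x\times s.
\end{equation}
An element whose adjoint is a nonzero multiple of $e$ lies in $J_0(e)$. The map $s\mapsto x\times s$ is Clifford multiplication, and is invertible if $q_e(x)\ne0$. If $O$ is split, the solutions of $s^\#=0$ form the $11$-dimensional cone of pure spinors, and the annihilator $A_s=\{x\in J_0(e)\mid x\times s=0\}$ of a pure spinor is maximal isotropic.

\item[(A2)] The group $\Str(J)(F)$ is transitive on the lines of rank one in $J_F$. For $y,z\in O$ there is a norm-preserving unipotent map $g_{y,z}$ such that $g_{y,z}e_1$ is the rank one element with $\xi_1=1$, $c_3=y$, $c_2=z$. Its trace is $1+a_3n(y)+a_2n(z)$. An analogous map takes $e_1+x$, where $x\in J_0(e_1)$ has $\xi_2\ne0$, to $e_1+\xi_2e_2+(q_{e_1}(x)/\xi_2)e_3$.

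\item[(A3)] Every primitive idempotent belongs to a frame. Suppose we are given a frame and elements $u_1,u_2$ of its Peirce spaces $J_{23},J_{31}$, with $r_i=\frac12T(u_i,u_i)\ne0$. Then there is an isomorphism $J(r_1,r_2,1/r_1r_2)\to J$ that carries the diagonal frame to the given one and $1[i]$ to $u_i$. It is unique up to $\Aut(O)$. This is the coordinatisation theorem together with the uniqueness of the coordinate algebra.

\item[(A4)] $J(a)\cong J(b)$ if and only if $n\otimes\qf{a_1,a_2,a_3}\cong n\otimes\qf{b_1,b_2,b_3}$.

\item[(A5)] For invertible $p$, the isotope $J^p$ has unit $p$ and norm $N/N(p)$. It depends only on the $\Str(J)(F)$-orbit of $p$. If $p=\sum p_ie_i$, then $J^p$ is the twist of $J$ by the square classes $(p_1,p_2,p_3)$, acting through the automorphisms $U_{1-2e_i}$. It has coordinate algebra $O$ and form $n\otimes\qf{a_1p_2p_3,\ a_2p_1p_3,\ a_3p_1p_2}$.
\end{itemize}

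\end{document}
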